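\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newenvironment{Proof}{\par\noindent\textbf{Proof:}}{\hfill$\square$\par\medskip}

\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\begin{center}
{\bf \Large Representation Rings and Suslin's Conjecture\\[3pt] on $SK_1$ over Global Fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The reduced Whitehead group $SK_1(A)$ of a central simple algebra $A$ over a field $F$ is the kernel of the reduced norm $K_1(A)\to F^*$. Wang \cite{Wang} proved that it vanishes when the index of $A$ is square-free, and also when $F$ is a number field. Platonov \cite{Platonov} gave the first examples in which it does not vanish, over iterated power series fields. In 1991 Suslin \cite{Suslin} conjectured that the first of Wang's theorems is sharp for every individual algebra: {\em if the index of $A$ is not square-free, then $SK_1(A\otimes_F L)\neq 0$ for some field extension $L$ of $F$.} By a theorem of Voskresenskii, this would imply that the variety $SL_1(A)$ is not stably rational.

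Merkurjev \cite{Mer93,Mer06} proved the conjecture for algebras whose index is divisible by $4$. At odd primes, it was reduced in \cite{RTY} to tensor products of two cyclic algebras. It is known for algebras of Platonov's type, and for others where an explicit element is detected by an invariant in Galois cohomology of degree four (see \cite{Wouters}). These arguments do not reach algebras over global or local fields. A proof of the general case was announced by Merkurjev in a preprint around 2014; we know of no published version, and we make no use of it. As far as we know, the published literature does not decide the conjecture for any division algebra of odd, non-square-free index over a number field.

\noindent It is the goal of this paper to prove the conjecture for all algebras over global and local fields, in a stronger quantitative form. Let $G=SL_1(A)$. The generic point of $G$ defines an element of $SK_1(A\otimes_F F(G))$, and we write $o(A)$ for its order. Suslin's conjecture asserts that $o(A)>1$ whenever the index of $A$ is not square-free. We obtain the following results.

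\begin{itemize}
\item If $F$ is a global or local field, of any characteristic, and $m^2$ divides the index of $A$, then $m$ divides $o(A)$ (Theorem \ref{global}). So Suslin's conjecture holds over $F$, and $SL_1(A)$ is not retract rational unless the index of $A$ is square-free. This bound says more than the conjecture does, even at the prime $2$. For instance, $4$ divides $o(A)$ when the index is $16$.
\item Over an arbitrary field, the conjecture holds for every algebra which is tamely ramified at a prime $p$ along some discrete valuation, with local index divisible by $p^2$ (Theorem \ref{ramified}). One ramified valuation of rank one is enough, and there is no condition on the residue field.
\item The conjecture holds for all algebras over $\mathbb{C}(x,y)$, and over iterated power series fields over a number field. It holds for all algebras of non-square-free exponent over a rational function field over a number field (Corollaries \ref{complete} and \ref{rational}).
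\end{itemize}

\noindent We do not prove the conjecture over all fields. What remains is described in the last section.

\noindent The proof has a parallel in Carlsson's paper \cite{Carlsson}. There the $K$-theory of a field is approached through a representation ring, by a derived base change along the augmentation. Under that operation a representation leaves only its dimension in degree zero, while the augmentation ideal produces classes in degree one. A similar pattern appears here for an algebraic group in place of a Galois group.

Let $l/k$ be a cyclic extension with generator $\sigma$, and let $B$ be a central simple $k$-algebra. For a ramified algebra, elements of $SK_1$ arise from invariant classes in $l^*/\Nrd(B_l^*)$ which fail to descend to $k^*$. The invariant classes are parametrized by the reductive group
$$\Gamma=\{(\lambda,u)\in l^*\times B_l^*\ :\ \Nrd(u)=\sigma(\lambda)/\lambda\},$$
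and we must show that the generic one does not descend. In degree zero, we use a theorem of Merkurjev \cite{Mer97}, which gives $K_0(\Gamma)=\Z$ and hence $\CH^2(\Gamma)=0$. This vanishing allows us to spread a generic descent out to a class in $H^1(\Gamma\times X,\K_2)$, where $X$ is the Severi--Brauer variety of $B$. In degree one, the standard representations of $\Gamma$ supply classes which $\sigma$ permutes, and comparison with them shows that no such class exists.

An algebra over a local field has no residue algebra $B$ to work with. We create one by extracting a root of a suitable uniformizer, a step resembling the Puiseux series example in \cite{Carlsson}.

\noindent The passage from $SK_1$ to the residue algebra is due to Platonov \cite{Platonov} and Ershov \cite{Ershov}. The computation of the $K$-theory of reductive groups from their representation rings is due to Levine, Panin and Merkurjev \cite{Levine,Panin,Mer97}. The use of $K$-cohomology to study the generic element of $SK_1$ goes back to Merkurjev \cite{Mer06}. The use of $\CH^2$ to control what dies in a function field is familiar from the work of Merkurjev and Suslin and of Peyre \cite{Peyre}.

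\section{Preliminaries}

We refer to \cite{Draxl,GS} for central simple algebras. The group $SK_1(A)$ and the subgroup $\Nrd(A^*)\subseteq F^*$ depend only on the Brauer class $[A]$. The group $SK_1(A)$ is killed by $\ind(A)$, and is the direct sum of the groups $SK_1(A_p)$, where the $A_p$ represent the primary components of $[A]$. For a division algebra $D$ we have $SK_1(D)=SL_1(D)/[D^*,D^*]$. Every element of a division algebra lies in a maximal subfield, so every element of $\Nrd(A^*)$ is a norm from a finite extension of $F$ which splits $A$.

\begin{Proposition}\label{generic}
The integer $o(A)$ is the least common multiple of the exponents of the groups $SK_1(A_L)$, as $L$ runs over the field extensions of $F$. In particular, it depends only on $[A]$, and it is divisible by $o(A_L)$ and by $o(A_p)$. If $o(A)>1$, then $G=SL_1(A)$ is not retract rational.
\end{Proposition}
\begin{Proof}
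The $o(A)$-th power of the generic point of $G$ is a product of commutators of matrices over $A_{F(G)}$. This identity holds over a dense open subset $U\subseteq G$. So $o(A)$ kills the class of every point of $U(L)$. If $L$ is infinite, then $G(L)$ is Zariski dense, since $G$ is unirational, and therefore $G(L)=U(L)\cdot U(L)$. If $L$ is finite, then $SK_1(A_L)=0$. This proves the first statement.

For the last one we use Voskresenskii's isomorphism $SK_1(A_L)\cong G(L)/R$ \cite[\S18.2]{Vos}. A retract rational group has a single $R$-equivalence class over every infinite field $L$.
\end{Proof}

If $A_p$ has index $p^r$ with $r\geq1$, there is an extension of degree $p^{r-1}$ times a number prime to $p$ over which its index is $p$. Wang's theorem and the transfer then give
\begin{equation}\label{upper}
o(A)\ \Big|\ \ind(A)\Big/\prod_{p\,\mid\,\ind(A)}p .
\end{equation}

\noindent We next recall some facts about the groups $H^i(Y,\K_j)$ for a smooth variety $Y$. They may be computed from the Gersten complex, and have the pull-backs, transfers and products described in \cite{Rost}. We have $H^i(Y,\K_i)=\CH^i(Y)$, and
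\begin{align}
H^1(Y\times\Gm,\K_2)&=H^1(Y,\K_2)\oplus t\cdot \Pic(Y),\label{gm}\\
H^1(Y\times\mathbb{P}^{n-1},\K_2)&=H^1(Y,\K_2)\oplus \mathcal{O}(Y)^*\cdot h\qquad(n\geq2).\label{pn}
\end{align}
Here $t$ is the coordinate on $\Gm$, and $h$ is the hyperplane class.

For $n\geq 2$ and any field $\kappa$, we have $H^0(SL_n^d,\K_j)=K_j(\kappa)$ for $j\leq 2$, and $\Pic(SL_n^d)=0$. The group $H^1(SL_n,\K_2)$ is infinite cyclic and is unchanged by extension of $\kappa$. The group $H^1(SL_n^d,\K_2)$ is the direct sum of its pull-backs along the $d$ projections. See \cite{SuslinGroups} and \cite[Part II, \S6]{GMS}.

Finally, let $X$ be the Severi--Brauer variety of a non-split algebra $B$. Then $\Pic(X)$ injects into the geometric Picard group $\Z h$, and its image is generated by $eh$, where $e$ is the order of $[B]$. The kernel of the restriction of Brauer classes to the function field of $X$ is generated by $[B]$. See \cite[\S5.4]{GS}.

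\begin{Lemma}\label{fibration}
Let $f:P\to Y$ be a smooth morphism of smooth integral varieties, whose fibres $P_y$ are geometrically integral and have only constant units. Let $\eta$ be the generic point of $Y$, and let $H^1(P_\eta,\K_2)^0$ be the kernel of the residue map
$$H^1(P_\eta,\K_2)\longrightarrow\bigoplus_{y\in Y^{(1)}}\Pic(P_y).$$
Then there is an exact sequence
$$H^1(P,\K_2)\longrightarrow H^1(P_\eta,\K_2)^0\longrightarrow \CH^2(Y)\stackrel{f^*}{\longrightarrow}\CH^2(P).$$
If in addition $H^0(P_\eta,\K_2)=K_2(\kappa(\eta))$, then the kernel of the first map is $f^*H^1(Y,\K_2)$.
\end{Lemma}
\begin{Proof}
We use the spectral sequence of \cite[\S8]{Rost},
$$E_1^{a,b}=\bigoplus_{y\in Y^{(a)}}H^b(P_y,\K_{2-a})\Longrightarrow H^{a+b}(P,\K_2).$$
We have $E_2^{0,1}=H^1(P_\eta,\K_2)^0$. The hypothesis on the fibres gives $E_2^{2,0}=\CH^2(Y)$, and the additional hypothesis gives $E_2^{1,0}=H^1(Y,\K_2)$. The result is the five term exact sequence.
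\end{Proof}

\noindent The following theorem is where representation theory enters. It is proved in \cite{Mer97}; see also \cite[\S6]{Mer05}.

\begin{Theorem}[Merkurjev]\label{factorial}
Let $H$ be a connected reductive group over a field. Suppose that its derived group $H'$ is simply connected and that $H/H'$ is a quasi-trivial torus. Then for every smooth quasi-projective $H$-variety $Y$, the forgetful map $K_0^H(Y)\to K_0(Y)$ is surjective.
\end{Theorem}

\noindent When $H$ is split, the forgetful map identifies $K_0(Y)$ with the base change $\Z\otimes_{R(H)}K_0^H(Y)$ along the augmentation of the representation ring.

We also need the structure of division algebras over a complete discretely valued field $L$, with residue field $k$ and uniformizer $\pi$. For $\beta\in\Br(k)$ and $\chi\in H^1(k,\Q/\Z)$, let $\tilde\beta$ and $\tilde\chi$ be their unramified lifts, and put
$$[\beta,\chi]=\tilde\beta+(\tilde\chi,\pi)\in\Br(L).$$
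We call a Brauer class {\em tame} if it is split by an unramified extension of $L$. This holds for all classes if $k$ is perfect, and for all classes of order prime to the characteristic of $k$. The following theorem goes back to Witt and Nakayama; see \cite[\S5]{JW}.

\begin{Theorem}\label{witt}
The map $(\beta,\chi)\mapsto[\beta,\chi]$ is an isomorphism from the group $\Br(k)\oplus H^1(k,\Q/\Z)$ to the group of tame classes. Let $l/k$ be the cyclic extension defined by $\chi$, and let $D$ be the division algebra in the class $[\beta,\chi]$. Then
$$\ind(D)=[l:k]\cdot\ind(\beta_l),$$
and the residue division algebra of $D$ has center $l$ and class $\beta_l$.
\end{Theorem}

\noindent For any extension $k'$ of $k$, there is a complete discretely valued extension $L'$ of $L$ with the same uniformizer $\pi$ and with residue field $k'$ \cite[$0_{\rm III}$, 10.3.1]{EGA}. The class $[\beta,\chi]$ restricts to $[\beta_{k'},\chi_{k'}]$ over $L'$. We refer to the passage from $L$ to $L'$ as {\em extending the residue field}.

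\section{Descent data for reduced norms}

Let $l/k$ be a cyclic extension, with Galois group generated by $\sigma$, and let $B$ be a central simple $k$-algebra. The subgroup $\mathcal{N}=\Nrd(B_l^*)$ of $l^*$ is stable under $\sigma$.

\begin{Definition}
By a {\em descent datum} for $(l/k,B)$ we will mean an element $\lambda\in l^*$ such that $\sigma(\lambda)/\lambda\in\mathcal{N}$. It is {\em effective} if $\lambda\in k^*\cdot\mathcal{N}$. We write $W(l/k,B)$ for the group of descent data modulo the effective ones.
\end{Definition}

The next proposition is the part of the Platonov--Ershov computation which we need.

\begin{Proposition}\label{platonov}
Let $L$ be a complete discretely valued field with residue field $k$. Let $A$ be an $L$-algebra of class $[\beta,\chi]$, let $B$ represent $\beta$, and let $l/k$ be the extension defined by $\chi$. Then the order of every element of $W(l/k,B)$ divides the order of some element of $SK_1(A)$.
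\end{Proposition}
\begin{Proof}
Let $D$ be the division algebra in the class of $A$, with valuation ring $\mathcal{O}_D$, uniformizer $\Pi$ and residue algebra $\Delta$. By Theorem \ref{witt}, $\Nrd(\Delta^*)=\mathcal{N}$. Put $\mathcal{N}^{\sigma-1}=\{\sigma(y)/y:y\in\mathcal{N}\}$, and define
$$\nu:\mathcal{O}_D^*\longrightarrow \mathcal{N}/\mathcal{N}^{\sigma-1},\qquad \nu(u)=\Nrd_\Delta(\bar u).$$
Conjugation by $\Pi$ induces an automorphism of $\Delta$ whose restriction to $l$ is a power of $\sigma$. So $\nu$ is invariant under this conjugation. Since $D^*=\mathcal{O}_D^*\rtimes\langle\Pi\rangle$, the map $\nu$ extends to a homomorphism on $D^*$, and it therefore vanishes on $[D^*,D^*]$.

Let $L_1/L$ be the unramified extension with residue field $l$. The index formula of Theorem \ref{witt} shows that $\ind(D_{L_1})=\ind(D)/[L_1:L]$, so $L_1$ embeds in $D$. Its centralizer $D_1$ is the division algebra of class $\tilde\beta_{L_1}$. Thus $D_1$ is unramified, and its residue algebra is $\Delta$. For $u\in D_1$ we have $\Nrd_D(u)=N_{L_1/L}\Nrd_{D_1}(u)$.

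Now let $\lambda$ be a descent datum, and choose $\bar u\in\Delta^*$ with $\Nrd_\Delta(\bar u)=\sigma(\lambda)/\lambda$. Then $N_{l/k}\Nrd_\Delta(\bar u)=1$. The composite $N_{L_1/L}\circ\Nrd_{D_1}$ is a smooth homomorphism of group schemes over $\mathcal{O}_L$. By Hensel's lemma, $\bar u$ lifts to a unit $u$ of $\mathcal{O}_{D_1}$ in its kernel, so $u\in SL_1(D)$.

Suppose that $u^m\in[D^*,D^*]$. Applying $\nu$, we find that $\sigma(\lambda^m)/\lambda^m=\sigma(y)/y$ for some $y\in\mathcal{N}$. Hence $\lambda^m/y\in k^*$, and $\lambda^m$ is effective.
\end{Proof}

\noindent There is a simpler statement when no ramification is present.

\begin{Proposition}\label{unramified}
If $A$ has class $[\beta,0]$, then $o(\beta)$ divides $o(A)$.
\end{Proposition}
\begin{Proof}
By extending the residue field and using Proposition \ref{generic}, it suffices to show that $SK_1(\beta)$ is a quotient of $SK_1(A)$. With $D$ and $\Delta$ as above, we have $D^*=\mathcal{O}_D^*\times\langle\pi\rangle$. So reduction carries $[D^*,D^*]$ into $[\Delta^*,\Delta^*]$. It carries $SL_1(D)$ onto $SL_1(\Delta)$ by Hensel's lemma.
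\end{Proof}

\section{The universal descent datum}\label{universal}

Throughout this section, $l/k$ is a cyclic extension of degree $d\geq 2$ with generator $\sigma$, and $B$ is a central simple $k$-algebra of degree $n$. We assume that
$$d\,[B]=0\ \text{ in }\Br(k),\qquad\text{and that $[B_l]$ has order $e\geq2$ in }\Br(l).$$
Let $X$ be the Severi--Brauer variety of $B$, and fix a separable closure $k_s\supseteq l$. Put $T=R_{l/k}\Gm$, and define
$$\Gamma=\{(\lambda,u)\in T\times R_{l/k}GL_1(B_l)\ :\ \Nrd(u)=\sigma(\lambda)/\lambda\}.$$
Over $l$ we have coordinates $\lambda_j\in\Gm$ and $u_j\in GL_1(B_l)$, indexed by $j\in\Z/d$. They are permuted cyclically by the Galois group, and $\Gamma_l$ is defined by the equations
$$\Nrd(u_j)=\lambda_{j+1}/\lambda_j .$$

Let $K=k(\Gamma)$, and write $lK$ for the field $l\otimes_kK$. The first coordinate of the generic point of $\Gamma$ is a descent datum for $(lK/K,B_K)$. We denote it again by $\lambda$, and call it the {\em universal descent datum}. Its norm is the unit
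$$t=\prod_j\lambda_j\in\mathcal{O}(\Gamma)^*.$$
The goal of this section is to prove that the order of $\lambda$ in $W(lK/K,B_K)$ is divisible by $e$. We begin with the information which the representation ring gives in degree zero.

\begin{Proposition}\label{chow}
$K_0(\Gamma)=\Z$, and $\CH^2(\Gamma)=0$.
\end{Proposition}
\begin{Proof}
There is an exact sequence
$$1\longrightarrow R_{l/k}SL_1(B_l)\longrightarrow\Gamma\longrightarrow T\longrightarrow1 .$$
The kernel is semisimple and simply connected, and $T$ is quasi-trivial. So Theorem \ref{factorial} applies to $\Gamma$ acting on itself by translation. Since $K_0^\Gamma(\Gamma)=K_0(k)=\Z$, we find that $K_0(\Gamma)=\Z$.

For any smooth variety, $\CH^2$ is isomorphic to the second graded piece of the topological filtration of $K_0$, the inverse being given up to sign by $c_2$ \cite[Example 15.3.6]{Fulton}. The result follows.
\end{Proof}

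\noindent We now define a numerical invariant of classes in degree one. Let $Y$ be a smooth geometrically integral variety over $k$ or over $l$, and let $z\in H^1(Y\times X,\K_2)$. Over $k_s$ the variety $X$ is a projective space. By (\ref{pn}), the class $z_{k_s}$ is the sum of a class pulled back from $Y_{k_s}$ and a class $\omega(z)\cdot h$, where
$$\omega(z)\in\mathcal{O}(Y_{k_s})^* .$$
The map $\omega$ is a homomorphism, and it commutes with pull-back in $Y$. It can be read off at the generic point: the restriction of $z$ to $X_{k_s(Y)}$ is $\omega(z)\cdot h$.

\begin{Proposition}\label{spread}
Suppose that $\lambda^m$ is effective. Then there is a class $z\in H^1(\Gamma\times X,\K_2)$ with $\omega(z)=t^m$.
\end{Proposition}
\begin{Proof}
Write $\lambda^m=\mu\cdot\Nrd(v)$, with $\mu\in K^*$ and $v\in B_{lK}^*$. There are a finite extension $K'$ of $lK$ which splits $B$, and an element $w\in K'^*$, such that $\Nrd(v)=N_{K'/lK}(w)$. Taking norms to $K$, we obtain
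$$t^m=\mu^d\cdot N_{K'/K}(w).$$
Since $d[B]=0$, there is a class $\theta\in\Pic(X)$ whose geometric class is $dh$. Consider
$$c=\mu\cdot\theta+N_{K'/K}(w\cdot h)\ \in\ H^1(X_K,\K_2).$$
Over $k_s(\Gamma)$, base change and the projection formula show that $c$ becomes $t^m\cdot h$.

Let $y$ be a point of $\Gamma$ of codimension one, and let $\bar y$ be a point of $\Gamma_{k_s}$ above it. The residue of $c$ at $y$ lies in $\Pic(X_{\kappa(y)})$, which injects into $\Pic(X_{\kappa(\bar y)})$. Its image there is $v_{\bar y}(t^m)h$, which is zero because $t$ is a unit on $\Gamma$.

So $c$ lies in the group $H^1(X_K,\K_2)^0$ of Lemma \ref{fibration}, for the projection $\Gamma\times X\to\Gamma$. Since $\CH^2(\Gamma)=0$ by Proposition \ref{chow}, the class $c$ is the restriction of a class $z$ on $\Gamma\times X$. Then $\omega(z)=t^m$.
\end{Proof}

\noindent It remains to determine which units can occur as values of $\omega$. For this we need the class in degree one which is attached to the standard representation. Consider the morphism
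$$g=\Nrd\times\mathrm{id}:GL_1(B)\times X\longrightarrow\Gm\times X .$$
The algebra $B$ splits over every residue field of $X$, so every fibre of $g$ is isomorphic to $SL_n$.

\begin{Lemma}\label{standard}
There is a class $\varepsilon\in H^1(GL_1(B)\times X,\K_2)$ whose restriction to the generic fibre of $g$ generates $H^1(SL_n,\K_2)$. For some $a\in k_s^*$ and $r\in\Z$ we have $\omega(\varepsilon)=a\cdot\Nrd^{\,r}$.
\end{Lemma}
\begin{Proof}
The fibres of $g$ have trivial Picard group. By Lemma \ref{fibration}, it suffices to show that $g^*$ is injective on $\CH^2(\Gm\times X)$. The composite of $g^*$ with restriction to $\{1\}\times X\subseteq GL_1(B)\times X$ is the restriction $\CH^2(\Gm\times X)\to\CH^2(\{1\}\times X)$. This is an isomorphism, since pull-back from $X$ to $\Gm\times X$ is surjective on Chow groups.

The second statement holds because every unit on $GL_n$ is a constant times a power of the determinant.
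\end{Proof}

\begin{Remark}{\em
On $X$, the algebra $B$ is the endomorphism algebra of a vector bundle. The resulting representation of $GL_1(B)$ defines a class in $K_1(GL_1(B)\times X)$, and one may take $\varepsilon$ to be its second Chern class (compare \cite{SuslinGroups}). We only use the properties stated in the lemma.}
\end{Remark}

\begin{Proposition}\label{units}
For every $z\in H^1(\Gamma\times X,\K_2)$, the unit $\omega(z)$ is a constant multiple of $\prod_j\lambda_j^{m_j}$, where each $m_j$ is divisible by $e$.
\end{Proposition}
\begin{Proof}
We work with the projection
$$f:(\Gamma\times X)_l\longrightarrow(T\times X)_l .$$
It is the fibre product of the $d$ base changes of $g$ along the dominant maps $(T\times X)_l\to\Gm\times X$ given by the characters $\lambda_{j+1}/\lambda_j$. In particular, every fibre of $f$ is isomorphic to $SL_n^d$.

Let $\varepsilon_j$ be the pull-back of $\varepsilon$ along $u_j\times\mathrm{id}$. Let $b_j$ be its restriction to the generic fibre $P_\eta$ of $f$. By Lemma \ref{standard} and the facts about $SL_n^d$ recalled in Section 2, the $b_j$ form a basis of the free abelian group $H^1(P_\eta,\K_2)$.

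The Galois group of $l/k$ acts on $(\Gamma\times X)_l$, compatibly with $f$, and permutes the $u_j$ cyclically. Since $\varepsilon$ is defined over $k$, it also permutes the $\varepsilon_j$ and the $b_j$ cyclically. The class $z$ is defined over $k$, so its restriction to $P_\eta$ is invariant. That restriction is therefore equal to $s\sum_jb_j$ for some integer $s$. By the last statement of Lemma \ref{fibration},
$$z_l=s\sum_j\varepsilon_j+f^*z'\qquad\text{for some }z'\in H^1((T\times X)_l,\K_2).$$

We apply $\omega$ to both terms on the right. By Lemma \ref{standard}, $\omega(\sum_j\varepsilon_j)$ is a constant multiple of
$$\prod_j(\lambda_{j+1}/\lambda_j)^r=1 .$$
Since $T_l=\Gm^d$, repeated use of (\ref{gm}) gives
$$H^1((T\times X)_l,\K_2)=H^1(X_l,\K_2)\oplus\bigoplus_j\lambda_j\cdot\Pic(X_l).$$
The map $\omega$ takes constant values on the first summand, and $\Pic(X_l)$ is generated by $eh$. So $\omega(z')$ has the stated form, and so does $\omega(z)$.
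\end{Proof}

\begin{Theorem}\label{main}
The order of the universal descent datum in $W(lK/K,B_K)$ is divisible by $e$.
\end{Theorem}
\begin{Proof}
Suppose that $\lambda^m$ is effective. By Propositions \ref{spread} and \ref{units}, the unit $t^m=\prod_j\lambda_j^m$ is a constant multiple of $\prod_j\lambda_j^{m_j}$, with $e\mid m_j$. The $\lambda_j$ are multiplicatively independent modulo constants on $\Gamma_{k_s}$. Hence $m=m_j$ for all $j$, and $e$ divides $m$.
\end{Proof}

\section{An example}

Let $E$ be the maximal real subfield of $\Q(\zeta_{19})$. It is cyclic of degree $9$ over $\Q$, and the prime $2$ is inert in $E$, since $2$ is a primitive root modulo $19$. Let $D$ be a cyclic algebra $(E/\Q,2)$. In this section we show that $o(D)=3$. The example contains all the steps of the general argument.

Over $\Q_2$, the algebra $D$ has class $[0,\chi]$, where $\chi$ is a character of order $9$ of the absolute Galois group of $\mathbb{F}_2$. So $D$ is a division algebra. The residue class $\beta$ is zero, and remains zero after any extension of the residue field. Thus every descent datum is effective, and Proposition \ref{platonov} gives no information as it stands.

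We therefore extend the residue field to $k=\mathbb{F}_2(x)$, lift $x$ to a unit, and adjoin a cube root $\pi'$ of the uniformizer $2/x$. Since $2=x\pi'^3$, the class of $D$ with respect to $\pi'$ is
$$[(\chi,x),\,3\chi].$$
The character $3\chi$ defines the cubic extension $l=\mathbb{F}_8(x)$. The class $\beta=(\chi,x)$ has order $9$ over $k$ and order $3$ over $l$.

Next we extend the residue field to the function field of the Severi--Brauer variety of $3\beta$. This kills $3\beta$, and $\beta$ still has order $3$ over the cubic extension. We are now in the situation of Section \ref{universal}, with $d=e=3$.

Finally we extend the residue field to the function field of $\Gamma$. By Theorem \ref{main} and Proposition \ref{platonov}, $3$ divides $o(D)$. By (\ref{upper}), $o(D)=3$. In particular, the $80$-dimensional $\Q$-variety $SL_1(D)$ is not stably rational, although $SK_1(D_L)=0$ for every number field $L$.

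\section{The case of a ramified algebra}

We now show how to extend the result of the previous section to a ramified algebra over any field.

\begin{Theorem}\label{ramified}
Let $A$ be a central simple algebra over a field $F$, and let $v$ be a discrete valuation on $F$ with residue field $k$. Suppose that the class of $A$ over the completion $F_v$ is tame, equal to $[\beta,\chi]$. Let $d$ be the order of $\chi$, let $l/k$ be the extension which it defines, and let $e$ be the order of $\beta_l$. Then
\begin{itemize}
\item[(a)] $\gcd(d,e)$ divides $o(A)$;
\item[(b)] if $m^2$ divides $d$, then $m$ divides $o(A)$.
\end{itemize}
In particular, if a prime $p$ divides $d$ and $p^2$ divides $\ind(A_{F_v})$, then $p$ divides $o(A)$, and Suslin's conjecture holds for $A$.
\end{Theorem}
\begin{Proof}
By Proposition \ref{generic}, we are free to replace $F$ by any extension. We first replace it by $F_v$.

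(a) We may assume that $\gcd(d,e)>1$. Let $k'$ be the function field of a Severi--Brauer variety of class $d\beta$. It is a regular extension of $k$, so $lk'/k'$ is cyclic of degree $d$. We have $d\beta_{k'}=0$. The kernel of $\Br(l)\to\Br(lk')$ is generated by $d\beta_l$, so $\beta_{lk'}$ has order $\gcd(d,e)$.

Thus Section \ref{universal} applies to $lk'/k'$ and an algebra $B$ of class $\beta_{k'}$. By Theorem \ref{main}, there is a regular extension $K$ of $k'$ such that $W(lK/K,B_K)$ contains an element of order divisible by $\gcd(d,e)$. We extend the residue field of $F_v$ to $K$, and apply Proposition \ref{platonov}.

(b) We extend the residue field to the rational function field $k(x)$, and lift $x$ to a unit. Then we adjoin an $m$-th root $\pi'$ of the uniformizer $\pi/x$. This is an Eisenstein extension, possibly inseparable. So the new field is again complete and discretely valued, with uniformizer $\pi'$ and residue field $k(x)$. Since $\pi=x\pi'^m$, the class of $A$ with respect to $\pi'$ is
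$$[\beta+(\chi,x),\ m\chi].$$

The character $m\chi$ has order $d/m$, which is divisible by $m$. Let $l_0\subseteq l$ be the extension of $k$ which it defines. The restriction of $\chi$ to $l_0$ has order $m$. Over $l_0((x))$, the class $\beta+(\chi,x)$ is $[\beta_{l_0},\chi_{l_0}]$, and by Theorem \ref{witt} its order is divisible by $m$. The same is then true of its order over $l_0(x)$. Part (a), applied to the new valuation, shows that $m$ divides $o(A)$.

For the last statement, recall that $\ind(A_{F_v})=d\cdot\ind(\beta_l)$. If $p^2$ divides $d$, we apply (b). Otherwise $p$ divides $\ind(\beta_l)$, hence $e$, and we apply (a).
\end{Proof}

\begin{Remark}{\em
Since $o(A_p)$ divides $o(A)$, the theorem may be applied one prime at a time. To draw a conclusion at $p$, we only need $A_p$ to be tame at $v$.}
\end{Remark}

\begin{Corollary}\label{complete}
Let $F$ be a complete discretely valued field with perfect residue field $k$. If Suslin's conjecture holds for all algebras over $k$, then it holds for all algebras over $F$.
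\end{Corollary}
\begin{Proof}
We may assume that $A$ has index $p^r$ with $r\geq2$. Its class is tame, say $[\beta,\chi]$. If $\chi\neq0$, we apply Theorem \ref{ramified}. If $\chi=0$, then $\beta$ has index $p^r$, and we apply Proposition \ref{unramified}.
\end{Proof}

\section{The case of a global field}

\begin{Theorem}\label{global}
Let $A$ be a central simple algebra over a global or local field $F$. If $m^2$ divides $\ind(A)$, then $m$ divides $o(A)$. Consequently, if $\ind(A)$ is not square-free, then $SK_1(A_{F(G)})\neq0$ for $G=SL_1(A)$, and $G$ is not retract rational.
\end{Theorem}
\begin{Proof}
It suffices to treat the case of a prime power $m>1$. If $F$ is global, the Albert--Brauer--Hasse--Noether theorem says that $\ind(A)$ is the least common multiple of the local indices. So there is a place $v$ such that $m^2$ divides $\ind(A_{F_v})$. If $F$ is local, we take $F_v=F$.

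Since $m^2\geq4$, the place $v$ is not archimedean. Its residue field is finite, so the class of $A_{F_v}$ is tame and has the form $[0,\chi]$. The order of $\chi$ is $\ind(A_{F_v})$. Theorem \ref{ramified}(b) now shows that $m$ divides $o(A)$. The last statement follows from Proposition \ref{generic}.
\end{Proof}

\noindent In view of (\ref{upper}), this determines $o(A)$ exactly when the index is cube-free: it is the product of the primes whose square divides $\ind(A)$.

The theorem also covers the outer forms of type $A$. If $A$ has an involution of the second kind and its center is a global field, then the special unitary group becomes $SL_1(A)$ over the center. So it is not retract rational unless $\ind(A)$ is square-free. Together with Corollary \ref{complete}, the theorem proves Suslin's conjecture over $k((t_1))\cdots((t_r))$ for every number field or $p$-adic field $k$.

\begin{Corollary}\label{rational}
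Let $k$ be a number field, a $p$-adic field, or an algebraically closed field of characteristic zero. Let $A$ be a central simple algebra over $k(x_1,\ldots,x_r)$. If $m^2$ divides the exponent of $A$, then $m$ divides $o(A)$. In particular, Suslin's conjecture holds for all algebras over $\mathbb{C}(x,y)$.
\end{Corollary}
\begin{Proof}
We use induction on $r$. The case $r=0$ is Theorem \ref{global}, or is trivial. For the inductive step, write the field as $k_0(x)$. Let $N$ be the exponent of $A$. Let $q$ be a prime dividing $N$, and let $q^a$ be the largest power of $q$ which divides it. We must show that $q^{\lfloor a/2\rfloor}$ divides $o(A)$. Consider the non-zero class $\gamma=(N/q)[A]$.

Suppose first that $\gamma$ has a non-zero residue at some closed point of the affine line. The residue $\chi$ of $A$ at that point is killed by $N$ but not by $N/q$. So its order is divisible by $q^a$, and Theorem \ref{ramified}(b) applies.

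Otherwise $\gamma$ comes from $\Br(k_0)$, by Faddeev's exact sequence \cite[\S6.4]{GS}. Choose a $k_0$-rational point at which $A$ is unramified, and let $\beta\in\Br(k_0)$ be the specialization of $A$ there. Then $N\beta=0$ and $(N/q)\beta=\gamma\neq0$, so $q^a$ divides the order of $\beta$. We conclude by the inductive hypothesis and Proposition \ref{unramified}.

The last statement follows because index and exponent coincide over $\mathbb{C}(x,y)$, by de Jong's theorem \cite{deJong}.
\end{Proof}

\section{Algebras without ramification}

Theorem \ref{ramified} and Proposition \ref{unramified} prove Suslin's conjecture for an algebra as soon as some chain of specializations leads to a tamely ramified algebra, without reducing the $p$-part of the local index below $p^2$. They give nothing for algebras which admit no such chain. An unramified Brauer class on a smooth projective variety over a finite field is an example.

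Ramification is used to move the question to the residue field. There the obstruction to spreading out a class lies in $\CH^2$, which $K_0$, and hence the representation ring, determines completely. We do not know how to reach codimension two for an unramified algebra.

There is also a gap between the lower bound of Theorem \ref{global} and the upper bound (\ref{upper}).

\noindent{\bf Question:} Let $A$ have index $p^r$ over a global field. We have shown that $o(A)=p^s$, with $\lfloor r/2\rfloor\leq s\leq r-1$. What is $s$ when $r\geq3$?

\end{document}
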